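\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Ad}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
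\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{\textbf{The generalized Kuga--Satake conjecture\\ in positive characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generalized Kuga--Satake conjecture predicts that a Galois representation coming from algebraic geometry can be lifted, through any central torus and after a finite extension, to one that again comes from algebraic geometry. We prove this for $\ell$-adic representations over every finitely generated field of positive characteristic. There is no restriction on the variety, the cohomological degree or the group. As a consequence, the $\ell$-adic motivic Galois group of such a field has simply connected derived identity component, which answers the analogue of a question of Serre.

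The main step is that an irreducible representation with determinant of finite order is motivic as soon as its endomorphism algebra is. To show this, we attach a Hecke operator to the endomorphism sheaf on a curve, using Hankel determinants of $L$-functions. This operator kills the Eisenstein spectrum and all but finitely many geometric classes of cusp forms, and its matrix coefficients vary motivically with the curve.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Motivic representations}
Let $K$ be a finitely generated field of characteristic $p>0$, with absolute Galois group $\Gamma_K$, and let $\ell\neq p$ be a prime. A \emph{model} of $K$ is a smooth connected $\F_p$-variety with function field $K$. By a \emph{representation} of $\Gamma_K$ we mean the generic stalk of a lisse $\Ql$-sheaf on some model. We call it \emph{motivic} if each of its Jordan--H\"older constituents is a subquotient of
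\[
H^i_c(Y_{\overline K},\Ql)(j)
\]
for some integers $i,j$ and some separated $K$-scheme $Y$ of finite type. One gets the same notion from smooth projective varieties over the perfect closure of $K$ (Lemma~\ref{lem:formal}). If $H$ is a linear algebraic group over $\Ql$, a homomorphism $\Gamma_K\to H(\Ql)$ is \emph{motivic} if its composite with a faithful representation of $H$ is motivic. Its composite with any representation of $H$ is then motivic.

The Weil conjectures give a necessary condition. An algebraic number $\alpha$ is a \emph{Weil $q$-number} of weight $w\in\mathbb Z$ if $q^m\alpha$ is an algebraic integer for some $m$ and all complex conjugates of $\alpha$ have absolute value $q^{w/2}$. A representation is \emph{of Weil type} if, on some model, its Frobenius eigenvalues at each closed point $x$ are Weil $q_x$-numbers. Motivic representations are of Weil type. The converse is equivalent to the following expectation, which underlies \cite[Conjecture 1.2.10]{Del80}; see \cite[\S1]{Dri12}.

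\begin{conj}[Deligne, Drinfeld]\label{conj:DD}
Every irreducible representation of $\Gamma_K$ with determinant of finite order is motivic.
\end{conj}

\subsection{The lifting problem: from K3 surfaces to arbitrary motives}
The primitive cohomology of a K3 surface is an orthogonal representation. Kuga--Satake \cite{KS67} and Deligne \cite{Del72} showed that it lifts to the spinor similitude group, and that the lift occurs in the cohomology of an abelian variety. Their construction depends on the equality $h^{2,0}=1$. Serre \cite[\S8]{Ser94} nevertheless asked whether the derived group of the connected motivic Galois group is simply connected, so that similar lifts would exist for all motives. Patrikis \cite{Pat19} developed this into a conjectural generalized Kuga--Satake theory. Both authors work in characteristic zero. In our setting the prediction reads as follows.

\begin{conj}[Generalized Kuga--Satake conjecture]\label{conj:KS}
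Let $\widetilde H\to H$ be a surjection of reductive groups over $\Ql$ whose kernel is a central torus, and let $\rho\colon\Gamma_K\to H(\Ql)$ be motivic. Then there is a finite extension $K'/K$ such that $\rho|_{\Gamma_{K'}}$ has a motivic lift $\Gamma_{K'}\to\widetilde H(\Ql)$.
\end{conj}

A continuous lift over a finite extension is easy to find. The difficulty is to produce a variety whose cohomology contains it.

\paragraph{Known cases.}
For finite $K$, Conjecture~\ref{conj:KS} follows from Honda--Tate theory. In transcendence degree one, both conjectures follow from the work of L.~Lafforgue \cite{Laf02}. The varieties used there are moduli spaces of shtukas, which are attached to curves over finite fields and have no known substitute in higher dimension. In transcendence degree at least two, Conjecture~\ref{conj:DD} is open; see \cite{KP21} for partial results in rank two. The classical Kuga--Satake construction is available in odd characteristic \cite{MP15}. In characteristic zero, lifts of the Galois representations were studied by Wintenberger \cite{Win95}, and Patrikis constructed motivic lifts for abelian motives \cite{Pat19} and for certain motives attached to rigid local systems \cite{Pat16}.

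\subsection{Main results}
The goal of this paper is to prove Conjecture~\ref{conj:KS} in every transcendence degree.

\begin{mainthm}\label{thm:lift}
Conjecture~\ref{conj:KS} holds for every finitely generated field $K$ of characteristic $p>0$.
\end{mainthm}

It is deduced from the following criterion.

\begin{mainthm}\label{thm:end}
Let $V$ be a representation of $\Gamma_K$ such that $\End(V)$ is motivic.
\begin{enumerate}[(i)]
\item If $V$ is irreducible and $\det V$ has finite order, then $V$ is motivic.
\item In general, $V$ is motivic if and only if it is of Weil type.
\end{enumerate}
\end{mainthm}

\begin{rmk}
These are statements about Galois representations. We do not show that the lift is cut out by an algebraic correspondence, which would be a case of the Tate conjecture. Nor do we prove Conjecture~\ref{conj:DD} itself, or the original conjectures of Serre and Patrikis over number fields. Our induction starts from Honda's theorem, for which there is no replacement over $\mathbb Q$.
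\end{rmk}

\subsection{Applications}

\paragraph{Serre's question.}
The semisimple motivic representations of $\Gamma_K$ form a Tannakian category. Let $\cG_K$ be its group. It is pro-reductive, and under the Tate and semisimplicity conjectures it is the motivic Galois group, over $\Ql$, of the perfect closure of $K$.

\begin{maincor}\label{cor:serre}
The derived group of the identity component of $\cG_K$ is simply connected.
\end{maincor}

\paragraph{Spin lifts in all degrees.}
The next statement applies to the primitive part of $H^{2i}(Y_{\overline K},\Ql)(i)$ for any smooth projective $Y$ and any $i$, and to all its non-degenerate subrepresentations.

\begin{maincor}\label{cor:spin}
Let $V$ be a motivic representation with an invariant non-degenerate quadratic form. Over a finite extension of $K$ there is a motivic representation $\mathbb S$ with an equivariant algebra isomorphism from $\End(\mathbb S)$ to the Clifford algebra of $V$ if $\dim V$ is even, and to the even Clifford algebra if $\dim V$ is odd.
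\end{maincor}

\paragraph{The conjecture of Deligne and Drinfeld.}
Conjecture~\ref{conj:DD} depends only on the Lie algebra of the monodromy group.

\begin{maincor}\label{cor:lie}
Let $V$ be irreducible with determinant of finite order, and let $\mathfrak g$ be the Lie algebra of its monodromy group. Then $V$ is motivic if and only if the adjoint representation of $\Gamma_K$ on $\mathfrak g$ is motivic.
\end{maincor}

\subsection{Sketch of the proof}
We prove Theorem~\ref{thm:end} by induction on the transcendence degree. Write $K=k(C)$ for a curve $C$ over a smaller field $k$, and spread $V$ out to a sheaf $\cE$ of rank $n$ on a family of curves over a model $B$ of $k$. Put $\cA=\End(\cE)$.

\medskip\noindent\textbf{Step 1 (A Hecke operator that detects $\cA$).}
On the fibre over $b\in B(\F_q)$, the sheaf $\cE$ corresponds to a cusp form on $\GL_n$. For a local system $\sigma$, the multiplicities of the constituents of $\cA$ in $\End(\sigma)$ bound the numbers of poles of certain $L$-functions. Hankel determinants of the coefficients of these $L$-functions give a Hecke operator $\Phi$ that is non-zero on $\cE$ and vanishes on $\sigma$ unless $\End(\sigma)$ is geometrically isomorphic to $\cA$ (Proposition~\ref{prop:Phi}). The formula for $\Phi$ involves only $\cA$, and its length is independent of $b$ and $q$.

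\medskip\noindent\textbf{Step 2 (Two computations of a trace).}
We compose $\Phi$ with the standard Hecke operator at a point $x$ and its dual at a point $y$, and sum diagonal matrix coefficients. Counting modifications of vector bundles shows that the result is a combination of trace functions of finitely many fixed motivic sheaves. The spectral expansion shows that it involves the trace function of $\cE\boxtimes\cE^\vee$. Hence $(V\boxtimes V^\vee)\otimes W$ is motivic for some non-zero representation $W$ of $\Gamma_k$ (Theorem~\ref{thm:relative}).

\medskip\noindent\textbf{Step 3 (Induction).}
The stalks of $\cE$ at closed points of the curve over $k$ are motivic by induction. Specializing $y$ and then $x$ removes the factors $V^\vee$ and $W$.

\medskip
The closest earlier argument is that of F{\ae}rgeman \cite{Fae24}, who shows that rigid local systems on complex curves are motivic by finding their Hecke eigensheaves inside sheaves of geometric origin. The operator $\Phi$ is a finite, function-theoretic substitute for Beilinson's spectral projector (see \cite{AGKRRV}). The view of Hecke matrices as motivic functions is taken from Kontsevich \cite{Kon09}, and the use of Hankel determinants to count poles goes back to Kronecker.

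\subsubsection*{Conventions}
Sheaves have coefficients in $\Ql$, and we fix an isomorphism $\Ql\cong\mathbb C$. We write $\Fr_x$ for the geometric Frobenius at $x$, $q_x$ for the size of the residue field, and $t_{\cF}(x)=\tr(\Fr_x|\cF)$. The \emph{monodromy group} of a representation is the Zariski closure of its image. A character of $\Gamma_K$ is \emph{constant} if it factors through the absolute Galois group of the algebraic closure of $\F_p$ in $K$. From \cite{Del80} we use the weight bounds for $H^*_c$ (3.3.1), the geometric semisimplicity of pure lisse sheaves on smooth varieties (3.4.1), and the fact that a representation of rank one is the product of a constant character and a character of finite order (1.3.4).

\section{Preliminaries}

\subsection{Formal properties of motivic representations}

\begin{lem}\label{lem:formal}\hfill
\begin{enumerate}[(i)]
\item An irreducible motivic representation is a subquotient of $H^i(Y_{\overline K},\Ql)(j)$ with $Y$ smooth and projective over the perfect closure of $K$. In particular it is pure and of Weil type.
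\item Motivic representations are stable under subquotients, extensions, tensor products and duals.
\item Let $\cM$ be a lisse sheaf on a normal connected $K$-variety $X$ with motivic generic stalk. Then the stalks of $\cM$ are motivic at all points of a dense open subset of $X$.
\item Let $L/K$ be a finitely generated extension. A representation of $\Gamma_K$ is motivic if and only if its restriction to $\Gamma_L$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Work over the perfect closure and argue by induction on $\dim Y$. By excision we may assume that $Y$ is smooth and connected, and we may shrink it. By \cite{dJ96} we may then assume that it has a finite \'etale cover $Y'$ which is a dense open subset of a smooth projective variety. The cohomology $H^*_c(Y)$ is a summand of $H^*_c(Y')$, and excision concludes.

(ii) This follows from the K\"unneth formula, and from (i) together with Poincar\'e duality.

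(iii) Over a dense open subset, each constituent of $\cM$ is a subquotient of a lisse sheaf $R^if_!\Ql(j)$. Apply proper base change.

(iv) One implication is base change. For the other, (iii) applied to a $K$-variety with function field $L$ reduces us to a finite extension, which we may assume separable. A representation $V$ embeds in $\mathrm{Ind}_L^K(V|_{\Gamma_L})$. Induction is exact, and it sends the cohomology of an $L$-scheme to the cohomology of the same scheme regarded over $K$.
\end{proof}

\begin{lem}[Direct images]\label{lem:push}
Let $X$ be a smooth $\F_p$-variety, let $g\colon Y\to X$ be smooth and projective, and let $\cM$ be a lisse subquotient of $R^jg_*\Ql(m)$. Let $h\colon Z\to X$ and $f\colon Z\to X'$ be morphisms of separated $\F_p$-schemes of finite type, with $X'$ integral. Then the generic stalk of $R^if_!h^*\cM$ is motivic for every $i$.
\end{lem}

\begin{proof}
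By hard Lefschetz and \cite{Del68}, the complex $Rg_*\Ql$ is the sum of its shifted cohomology sheaves. So $R^if_!h^*R^jg_*\Ql$ is a summand of the $(i+j)$-th direct image with compact support of $\Ql$ along $Z\times_XY\to X'$. The sheaf $R^jg_*\Ql$ is pure, hence semisimple on $X_{\Fb}$. The short exact sequences exhibiting $\cM$ as a subquotient therefore split over $\Fb$, and they remain exact after applying $R^if_!h^*$.
\end{proof}

\begin{lem}[Continuous lifts]\label{lem:isog}
Let $H'\to H$ be an isogeny of linear algebraic groups over $\Ql$. A continuous homomorphism from a profinite group to $H(\Ql)$ lifts continuously to $H'(\Ql)$ on an open subgroup.
\end{lem}

\begin{proof}
There is a finite extension $E$ of $\mathbb Q_\ell$ over which the isogeny is defined and such that the image lies in $H(E)$. A small compact open subgroup of $H'(E)$ maps isomorphically onto an open subgroup of $H(E)$.
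\end{proof}

\subsection{Weights and Weil numbers}
Weil $q$-numbers form a group of $\ell$-adic units. The following consequence of Honda's theorem is standard; compare \cite[\S2]{Mil94}.

\begin{lem}\label{lem:honda}
A constant character of Weil type is motivic.
\end{lem}

\begin{proof}
Let $\F_q$ be the field of constants and $\alpha$ the value on Frobenius. Some power $\alpha^e$ is a Weil $q^e$-number, so $\alpha$ is a Weil $q$-number. After a Tate twist it is an algebraic integer of weight $w\geq1$, hence of weight one with respect to $q^w$. By the Honda--Tate theorem \cite{Tat71}, it is a Frobenius eigenvalue on $H^1$ of an abelian variety $Y$ over $\F_{q^w}$. Regard $Y$ as an $\F_q$-scheme. Its $H^1$ then has an eigenvalue $\beta$ with $\beta^w=\alpha$, so $\alpha$ occurs in $H^w$ of $Y^w$.
\end{proof}

\begin{lem}\label{lem:weight}
Let $V$ be irreducible with determinant of finite order. Then the identity component of its monodromy group is semisimple.
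\end{lem}

\begin{proof}
Choose a finite Galois extension $K'/K$ over which the monodromy group is connected. Over $K'$ we have $V=\bigoplus V_i$, where the $V_i$ are irreducible and conjugate under $\Gamma_K$. Each $\det V_i$ is constant up to a character of finite order, and constant characters are invariant under conjugation. So the $\det V_i$ agree up to finite order. Their product has finite order, hence each of them does. The monodromy group is reductive and its connected centre acts by scalars on each $V_i$. This centre is therefore trivial.
\end{proof}

\subsection{Trace functions}

\begin{lem}[Separation]\label{lem:sep}
Let $X$ be a smooth geometrically connected variety over a finite field. Let $\cP,\cF_1,\dots,\cF_r$ be pure lisse sheaves on $X$. Assume that $\cP$ is geometrically irreducible and is not a geometric constituent of any $\cF_i$. Then there is a finite extension $\F_q$ of the ground field such that $t_{\cP}$ is not a linear combination of the $t_{\cF_i}$ on $X(\F_q)$.
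\end{lem}

\begin{proof}
After a finite extension, all constituents of the $\cF_i$ are geometrically irreducible. Two such sheaves that are geometrically isomorphic differ by a constant character, so their trace functions on each $X(\F_q)$ are proportional. It thus suffices to prove linear independence, for large $q$, for finitely many pure sheaves that are geometrically irreducible and pairwise geometrically non-isomorphic. Let $t_a$ be their trace functions, rescaled to weight zero. The trace formula and the weight bounds give
\[
q^{-\dim X}\sum_{x\in X(\F_q)}t_a(x)\overline{t_{a'}(x)}=\delta_{aa'}+O(q^{-1/2}).
\]
This Gram matrix is invertible for large $q$.
\end{proof}

\section{A Hecke operator attached to an endomorphism sheaf}\label{S:hecke}

In this section $C$ is a smooth projective geometrically connected curve of genus $g$ over $\F_q$, with function field $F$ and ad\`ele ring $\Ad$. We fix $n\geq2$ and a set $S\subseteq C(\F_q)$ with at least two elements, and we put
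\[
U=C\setminus S,\qquad c=2g-2+|S|.
\]

\subsection{Automorphic forms of Iwahori level}
A \emph{flagged bundle} is a vector bundle of rank $n$ on $C$ with a complete flag in its fibre at each point of $S$. Let $I\subseteq\GL_n(\Ad)$ be the product of the standard Iwahori subgroups at $S$ and the standard maximal compact subgroups elsewhere. Then
\[
\cX=\GL_n(F)\Ad^\times\backslash\GL_n(\Ad)/I
\]
is the set of flagged bundles up to isomorphism and up to tensoring by line bundles. Haar measure gives each point of $\cX$ a positive mass.

For a closed point $v\in U$ and a dominant coweight $\lambda$, let $T_{v,\lambda}$ be the operator that sums a function over all modifications of type $\lambda$ at $v$. These operators give a bounded action on $L^2(\cX)$ of the tensor product $\TT$ of the spherical Hecke algebras at the places of $U$.

By a \emph{parameter} we mean a semisimple lisse Weil sheaf $\sigma$ of rank $n$ on $U$ on which the inertia groups at $S$ act unipotently. The Satake isomorphism \cite{Gro98} attaches to it a character $T\mapsto T(\sigma)$ of $\TT$. We need two of its properties.
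\begin{enumerate}[(S1)]
\item For $\mu=(1,0,\dots,0)$ and $\mu^*=(0,\dots,0,-1)$, one has
\[
T_{v,\mu}(\sigma)=q_v^{(n-1)/2}t_\sigma(v),\qquad T_{v,\mu^*}(\sigma)=q_v^{(n-1)/2}t_{\sigma^\vee}(v).
\]
\item For $e\geq1$ there is an element $P_{v,e}\in\TT$ with $P_{v,e}(\sigma)=\tr(\Fr_v^e|\End(\sigma))$. It is a linear combination of the $T_{v,\lambda}$ with $\sum\lambda_i=0$ and $|\lambda_i|\leq e$, whose coefficients depend on $v$ only through $q_v$.
\end{enumerate}

\begin{thm}[{Lafforgue \cite[Th\'eor\`eme VI.9, Corollaire VII.5]{Laf02}}]\label{thm:laf}
For each $r\geq1$ there is a bijection $\pi\mapsto\sigma_\pi$ between cuspidal automorphic representations of $\GL_r(\Ad)$ with central character of finite order and irreducible representations of $\Gamma_F$ of rank $r$ with determinant of finite order. It matches Satake parameters with Frobenius eigenvalues and central characters with determinants, and it is compatible with the local Langlands correspondence. Each $\sigma_\pi$ is pure of weight zero.
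\end{thm}

By twisting, the bijection extends to all cuspidal $\pi$ and all irreducible Weil sheaves. Local compatibility implies that $\pi_v$ has an Iwahori-fixed vector exactly when inertia at $v$ acts unipotently on $\sigma_\pi$; see also \cite[\S1]{DF13}.

\begin{lem}\label{lem:eis}
Let $T\in\TT$ satisfy $T(\sigma)=0$ for every reducible parameter $\sigma$. Then $T$ vanishes on the orthogonal complement of the cusp forms in $L^2(\cX)$.
\end{lem}

\begin{proof}
By the decomposition along cuspidal data \cite[II.1.12, II.2.4]{MW95}, this complement is the closed span of the $I$-invariant pseudo-Eisenstein series attached to cuspidal representations $\pi_1\otimes\dots\otimes\pi_s$ of proper Levi subgroups. Such a series is obtained, equivariantly for $\TT$, from a family of $I$-invariant vectors
\[
\phi_\chi\in\mathrm{Ind}(\pi_1\chi_1\otimes\dots\otimes\pi_s\chi_s),
\]
where each $\chi_i$ is a character of the degree of the determinant. If the family is non-zero, then each $\pi_i$ is unramified on $U$ and has Iwahori-fixed vectors at $S$. So $\sigma_\chi=\bigoplus\sigma_{\pi_i\chi_i}$ is a reducible parameter, and $T\phi_\chi=T(\sigma_\chi)\phi_\chi=0$.
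\end{proof}

The next lemma is Harder's theorem on the support of cusp forms \cite{Har74}. We recall the proof because we need a bound that does not depend on $q$.

\begin{lem}\label{lem:harder}
If a cusp form on $\cX$ is non-zero at a flagged bundle $\cV$, then consecutive Harder--Narasimhan slopes of the underlying vector bundle differ by at most $c$.
\end{lem}

\begin{proof}
Suppose that the gap at a step $\cV_1$ of the filtration exceeds $c$, and put $\cV_2=\cV/\cV_1$. Represent $\cV$ by $a\in\GL_n(\Ad)$, and let $N$ be the unipotent radical of the parabolic subgroup over $F$ that stabilizes the generic fibre of $\cV_1$. The group $N(\Ad)\cap aIa^{-1}$ contains the lattice $N_0$ of integral ad\`elic sections of $\mathcal Hom(\cV_2,\cV_1)(-S)$. Moreover
\[
N(F)\backslash N(\Ad)/N_0=H^1\bigl(C,\mathcal Hom(\cV_2,\cV_1)(-S)\bigr)=\Hom\bigl(\cV_1,\cV_2\otimes\omega_C(S)\bigr)^\vee=0
\]
by comparison of slopes. The value of the form at $a$ therefore equals its constant term along $N$, which is zero.
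\end{proof}

\subsection{Hankel determinants}

\begin{lem}[Kronecker]\label{lem:hankel}
Let $\sum a_it^i=P(t)/R(t)$, where $P$ and $R$ are polynomials with $R(0)=1$. Let $N>\deg P$ and $m\geq1$, and put $D=\det(a_{N+r+s})_{0\leq r,s<m}$.
\begin{enumerate}[(i)]
\item If $\deg R<m$, then $D=0$.
\item If $\deg R=m$ and $P,R$ are coprime, then $D\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $R=\sum r_kt^k$. Then $\sum_kr_ka_{i-k}=0$ for $i\geq N$. In case (i) this is a linear relation among the first $\deg R+1$ columns.

In case (ii), suppose that $b_r=\sum_{s<m}c_sa_{N+r+s}$ vanishes for $0\leq r<m$. The recurrence gives $b_r=0$ for all $r\geq0$. So $\bigl(\sum_sc_st^{m-1-s}\bigr)P/R$ is a polynomial. As $R$ has degree $m$ and is prime to $P$, all $c_s$ vanish.
\end{proof}

\subsection{The operator \texorpdfstring{$\Phi$}{Phi}}\label{SS:Phi}
Let $G\subseteq\SL_n$ be a connected semisimple subgroup acting irreducibly. Let $\cE$ be a lisse sheaf of rank $n$ on $U$ satisfying the following condition.
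\begin{enumerate}
\item[(E)] The sheaf $\cE$ is given by a homomorphism $\pi_1(U)\to G(\Ql)$, the image of $\pi_1(U_{\Fb})$ is Zariski dense in $G$, and inertia at $S$ acts unipotently.
\end{enumerate}
By Theorem~\ref{thm:laf}, $\cE$ is pure of weight zero. Decomposing the matrix algebra under $G$ gives
\[
\cA=\End(\cE)=\bigoplus_j\cA_j^{\oplus m_j},
\]
where the $\cA_j$ are geometrically irreducible and pairwise geometrically non-isomorphic. Define elements $a_{j,i}\in\TT$ by
\begin{equation}\label{eq:a}
\sum_{i\geq0}a_{j,i}t^i=\exp\Bigl(\sum_{v\in|U|}\sum_{e\geq1}\tr(\Fr_v^e|\cA_j^\vee)\,P_{v,e}\,\frac{t^{e\deg v}}e\Bigr).
\end{equation}
Put $N=n^4c+n^2+1$ and
\begin{equation}\label{eq:Phi}
\Phi=\prod_j\det\bigl(a_{j,N+r+s}\bigr)_{0\leq r,s<m_j}\in\TT.
\end{equation}

\begin{prop}\label{prop:Phi}
One has $\Phi(\cE)\neq0$. If $\sigma$ is a parameter with $\Phi(\sigma)\neq0$, then $\End(\sigma)$ is geometrically isomorphic to $\cA$, and $\sigma$ is geometrically irreducible.
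\end{prop}

\begin{proof}
Put $\cM=\cA_j^\vee\otimes\End(\sigma)$. The value of the series \eqref{eq:a} at $\sigma$ is the $L$-function of $\cM$. Since $U$ is affine, it equals
\[
\frac{\det\bigl(1-t\Fr\,|\,H^1_c(U_{\Fb},\cM)\bigr)}{\det\bigl(1-t\Fr\,|\,H^2_c(U_{\Fb},\cM)\bigr)}.
\]
The sheaf $\End(\sigma)$ is geometrically semisimple. So the degree $h_j$ of the denominator is the geometric multiplicity of $\cA_j$ in $\End(\sigma)$, and in particular $h_j\leq n^2$. As $\cM$ is tame, the Grothendieck--Ogg--Shafarevich formula shows that the numerator has degree $h_j+c\rk\cM<N$.

If $\Phi(\sigma)\neq0$, Lemma~\ref{lem:hankel}(i) gives $h_j\geq m_j$ for all $j$. Both $\cA$ and $\End(\sigma)$ have rank $n^2$, so they are geometrically isomorphic. The geometric invariants of $\End(\sigma)$ then form a line, and $\sigma$ is geometrically irreducible.

For $\sigma=\cE$ we have $h_j=m_j$. The group $H^1_c$ has weights at most $1$ and $H^2_c$ has weight $2$. So the numerator and denominator are coprime, and Lemma~\ref{lem:hankel}(ii) applies.
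\end{proof}

\begin{lem}[Finiteness]\label{lem:finite}
Up to isomorphism, there are only finitely many lisse sheaves $\sigma$ on $U_{\Fb}$ with trivial determinant, unipotent inertia at $S$ and $\End(\sigma)\cong\cA$.
\end{lem}

\begin{proof}
The geometric monodromy group of $\cA$ is the image $\overline G$ of $G$ in $\PGL_n$. An isomorphism $\End(\sigma)\cong\cA$ identifies the projective linear group of a stalk of $\sigma$ with a closed subgroup of the linear group of the stalk of $\cA$. This subgroup contains the monodromy, hence contains $\overline G$. The projectivization of $\sigma$ is thus induced by an algebraic homomorphism $\overline G\to\PGL_n$. There are finitely many of these up to conjugacy, because they lift to $n$-dimensional representations of the simply connected cover of $\overline G$.

Two sheaves as in the statement with the same projectivization differ by a character with values in $\mu_n$. Since inertia acts unipotently on both, this character is unramified at $S$. Finally, $H^1(C_{\Fb},\mathbb Z/n)$ is finite.
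\end{proof}

\section{Hecke operators in families of curves}\label{S:families}

\subsection{Setting}\label{SS:setting}
Let $B$ be a model of a field $k$. Let $\cC\to B$ be a smooth projective family of geometrically connected curves of genus $g$. Let $S$ be a set of at least two disjoint sections, with complement $\cU$. Let $G\subseteq\SL_n$ be as in Section~\ref{SS:Phi}, let $\cE$ be a lisse sheaf on $\cU$ given by a homomorphism $\pi_1(\cU)\to G(\Ql)$, and write $\End(\cE)=\bigoplus\cA_j^{\oplus m_j}$ as before. We assume:
\begin{enumerate}[(H1)]
\item the restriction of $\cE$ to each closed fibre of $\cU\to B$ satisfies (E);
\item each $\cA_j$ is a subquotient of a Tate twist of a higher direct image of $\Ql$ under a smooth projective morphism to $\cU$.
\end{enumerate}
Put $\cU^2=\cU\times_B\cU$ and $\cP=\cE\boxtimes\cE^\vee$. The aim of this section is the following result.

\begin{thm}\label{thm:relative}
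There is a non-zero representation $W$ of $\Gamma_k$ such that the generic stalk of $\cP\otimes W$ on $\cU^2$ is motivic.
\end{thm}

\subsection{A trace on the Hecke algebra}
Consider a vector bundle on a fibre of $\cC\to B$ that satisfies the conclusion of Lemma~\ref{lem:harder}. After tensoring by a line bundle, all its slopes lie in $[2g,\,2g+1+nc]$. It is then globally generated, and its degree and number of sections are bounded in terms of $n$, $g$ and $c$. Take the locally free loci in the corresponding finitely many relative Quot schemes, and add flags along $S$. This gives a quasi-projective $B$-scheme $Q$ with a family $(\cV_u)_{u\in Q}$ of flagged bundles. For every $b\in B(\F_q)$, the image of $Q_b(\F_q)$ in the set $\cX$ attached to $\cC_b$ contains the support of every cusp form.

Fix $b\in B(\F_q)$. For $u\in Q_b(\F_q)$, define a function on $\cX$ by
\[
e_u(\cV)=\sum_{L\in\Pic(\cC_b)}\#\Isom(\cV,\cV_u\otimes L),
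\]
where isomorphisms respect the flags. It is a positive multiple of the indicator function of the class of $\cV_u$. For $T\in\TT$, put
\[
\tau(T)=\sum_{u\in Q_b(\F_q)}(Te_u)(\cV_u)=\sum_{u\in Q_b(\F_q)}w_u\langle Te_u,e_u\rangle,
\]
where the numbers $w_u>0$ do not depend on $T$. We will compute in two ways the function
\[
\kappa_b(x,y)=q^{1-n}\,\tau\bigl(T_{x,\mu}T_{y,\mu^*}\Phi\bigr),\qquad (x,y)\in\cU^2_b(\F_q).
\]

\begin{prop}[Spectral side]\label{prop:spectral}
One has
\[
\kappa_b(x,y)=\sum_\pi c_\pi\,\Phi(\sigma_\pi)\,t_{\sigma_\pi}(x)\,t_{\sigma_\pi^\vee}(y),
\]
where $\pi$ runs over the finitely many cuspidal representations with trivial central character and $\pi^I\neq0$, and where every $c_\pi$ is positive.
\end{prop}

\begin{proof}
The space of cusp forms is the orthogonal sum of the $\pi^I$, and it is finite-dimensional by Lemma~\ref{lem:harder}. By Proposition~\ref{prop:Phi} and Lemma~\ref{lem:eis}, $\Phi$ kills its orthogonal complement. The formula follows from (S1), with $c_\pi=\sum_uw_u\|\mathrm{pr}_\pi e_u\|^2$. A non-zero vector of $\pi^I$ is non-zero at some $\cV_u$, so $c_\pi>0$.
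\end{proof}

\begin{prop}[Geometric side]\label{prop:geometric}
There are a dense open subset $\Omega\subseteq\cU^2$ and irreducible pure lisse sheaves $\cF_1,\dots,\cF_r$ on $\Omega$, with motivic generic stalks, having the following property. For every finite field $\F_q$ and every $b\in B(\F_q)$, the function $\kappa_b$ on $\Omega_b(\F_q)$ is a linear combination of the $t_{\cF_i}$.
\end{prop}

The coefficients of the combination are allowed to depend on $q$.

\begin{proof}
\emph{Step 1: a finite list of words.}
Consider triples $(d,\lambda,\cM)$, where $d\geq1$, $\lambda$ is a dominant coweight with $\sum\lambda_i=0$, and $\cM$ is a tensor product of exterior powers of the $\cA_j^\vee$. Put
\[
O(d,\lambda,\cM)=\sum_{v\in|\cU_b|,\ \deg v=d}t_{\cM}(v)\,T_{v,\lambda}.
\]
By Newton's identities, $\tr(\Fr_v^e|\cA_j^\vee)$ is a universal integral combination of functions $t_{\cM}(v)$ with $\cM$ of this form. By (S2), \eqref{eq:a} and \eqref{eq:Phi}, the operator $\Phi$ is therefore a linear combination of products
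\[
O_\omega=\prod_{i=1}^sO(d_i,\lambda_i,\cM_i).
\]
Here the word $\omega=(d_i,\lambda_i,\cM_i)_{1\leq i\leq s}$ runs through a finite list that depends on neither $b$ nor $q$. It suffices to treat the function $\kappa_{b,\omega}(x,y)=\tau(T_{x,\mu}T_{y,\mu^*}O_\omega)$ for a single word.

\smallskip\noindent\emph{Step 2: a scheme of modifications.}
Let $f\colon Z\to\cU^2$ be the scheme whose fibre over $(x,y)$ classifies the following data on the corresponding curve:
\begin{itemize}
\item a point $u$ of $Q$;
\item for each $i$, an ordered tuple $(v_{i,1},\dots,v_{i,d_i})$ of distinct points of $\cU$;
\item a chain of modifications of $\cV_u$, first of type $\mu$ at $x$, then of type $\mu^*$ at $y$, and then, for $i=1,\dots,s$, of type $\lambda_i$ simultaneously at all points of the $i$-th tuple;
\item a point $L$ of $\Pic^0(\cC/B)$, and an isomorphism of flagged bundles from the last term of the chain to $\cV_u\otimes L$.
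\end{itemize}
Here $L$ is represented by the Poincar\'e bundle rigidified along one section in $S$. Modifications of a given type are parametrized by locally closed subschemes of Quot schemes, and isomorphisms by affine schemes of finite type. Hence $f$ is separated and of finite type.

Let $\cM_\omega=\bigotimes_{i,a}v_{i,a}^*\cM_i$, a lisse sheaf on $Z$. Rotating each tuple by one step defines an automorphism $\gamma$ of finite order of the pair $(Z,\cM_\omega)$ over $\cU^2$.

\smallskip\noindent\emph{Step 3: the trace formula.}
Let $(x,y)\in\cU^2_b(\F_q)$, and twist the fibre of $Z$ over $(x,y)$ by $\gamma$. An $\F_q$-point of the twist consists of closed points $v_i$ of degree $d_i$, a geometric point above each $v_i$, and remaining data defined over $\F_q$. The trace of Frobenius on the twisted sheaf at this point is $\prod_it_{\cM_i}(v_i)$. The whole chain preserves the degree, so only line bundles of degree zero contribute to $e_u$. The Grothendieck trace formula gives
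\[
d_1\cdots d_s\cdot\kappa_{b,\omega}(x,y)=\sum_i(-1)^i\tr\bigl(\gamma\Fr_{(x,y)}\,|\,R^if_!\cM_\omega\bigr).
\]
The right-hand side is a linear combination of the trace functions of the $\gamma$-eigensheaves in the $R^if_!\cM_\omega$.

\smallskip\noindent\emph{Step 4: the sheaves are motivic.}
Each $\cA_j^\vee$ is again one of the summands of $\End(\cE)$. By (H2) and the K\"unneth formula, $\cM_\omega$ is the pullback of a sheaf as in Lemma~\ref{lem:push} on a fibre power of $\cU$ over $B$. So the sheaves $R^if_!\cM_\omega$ have motivic generic stalks. Choose $\Omega$ such that, for all the finitely many words, these sheaves are lisse with pure constituents. Let $\cF_1,\dots,\cF_r$ be the constituents.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relative}}
Let $\varphi\colon\Omega\to B$ be the projection. Shrink $B$ so that $\varphi$ is surjective and all the sheaves
\[
R^4\varphi_!(\cF_i\otimes\cP^\vee)
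\]
are lisse. Fix a closed point $b_0\in B$. We claim that $\cP|_{\Omega_{b_0}}$ is a geometric constituent of some $\cF_i|_{\Omega_{b_0}}$.

Let $b\in B(\F_q)$ run over the points lying above $b_0$, with $\F_q$ arbitrary. By Proposition~\ref{prop:Phi} and Lemma~\ref{lem:finite}, the sheaves $\sigma_\pi$ that contribute to Proposition~\ref{prop:spectral} fall into finitely many geometric isomorphism classes. Choose representatives $\sigma_0=\cE,\sigma_1,\dots,\sigma_m$ over a common finite field, and from now on let $\F_q$ contain this field. The $\sigma_a$ are pure and geometrically irreducible.

If $\sigma_\pi$ is geometrically isomorphic to $\sigma_a$, the two differ by a constant character. Such a twist changes neither $\End(\sigma_a)$ nor $\sigma_a\boxtimes\sigma_a^\vee$. Thus
\[
\kappa_b=\sum_{a=0}^mC_a\,\Phi(\sigma_a)\,t_{\sigma_a\boxtimes\sigma_a^\vee},
\]
where $C_a$ is the sum of the $c_\pi$ with $\sigma_\pi$ geometrically isomorphic to $\sigma_a$. By Theorem~\ref{thm:laf}, $\cE|_{\cU_b}$ is one of the $\sigma_\pi$, so $C_0>0$. Also $\Phi(\sigma_0)\neq0$ by Proposition~\ref{prop:Phi}.

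Comparing with Proposition~\ref{prop:geometric}, we see that for every such $q$ the function $t_{\cP}$ on $\Omega_b(\F_q)$ lies in the span of the $t_{\cF_i}$ and the $t_{\sigma_a\boxtimes\sigma_a^\vee}$ with $a\geq1$. The sheaves $\sigma_a\boxtimes\sigma_a^\vee$, for $0\leq a\leq m$, are geometrically irreducible and pairwise geometrically non-isomorphic. The claim now follows from Lemma~\ref{lem:sep}.

Take $i$ as in the claim. The sheaf $\cF_i|_{\Omega_{b_0}}$ is pure, hence geometrically semisimple. So $\cF_i\otimes\cP^\vee$ has non-zero geometric coinvariants on the smooth surface $\Omega_{b_0}$. Up to a Tate twist, these coinvariants form the stalk of $R^4\varphi_!(\cF_i\otimes\cP^\vee)$ at $b_0$. This sheaf is lisse, so its generic stalk is non-zero too. In other words,
\[
\Hom_\Delta(\cF_i,\cP)\neq0,\qquad\text{where }\Delta=\pi_1(\Omega_{\overline k}).
\]
The group $\Delta$ is normal in $\pi_1(\Omega_k)$, with quotient $\Gamma_k$. Let $W'$ be an irreducible $\Gamma_k$-subrepresentation of $\Hom_\Delta(\cF_i,\cP)$, and put $W=W'^\vee$. Evaluation gives a non-zero map $\cF_i\to\cP\otimes W$ on $\Omega_k$.

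The restriction $\cP|_\Delta$ is irreducible. Indeed it is semisimple, and the constructible sheaf $R^4\varphi_!\End(\cP)$ has rank one at all closed points by (H1), hence at the generic point. It follows that $\cP\otimes W$ is irreducible, so it is a quotient of $\cF_i$. Its generic stalk is therefore motivic. \qed

\section{Proof of the main theorems}

\subsection{Proof of Theorem~\ref{thm:end}}
We first show that (i) implies (ii) over any given field. Each constituent of $V$ can be written as $V_0\otimes\chi$, with $\chi$ constant and $\det V_0$ of finite order. The representation $\End(V_0)$ is a subquotient of $\End(V)$, so $V_0$ is motivic by (i). If $V$ is of Weil type, then so is $\chi$, and $\chi$ is motivic by Lemma~\ref{lem:honda}. Hence $V$ is motivic. The converse is Lemma~\ref{lem:formal}(i).

We now prove (i) by induction on the transcendence degree $d$ of $K$ over $\F_p$. By Lemma~\ref{lem:formal}(iv), we may replace $K$ by a finite extension at any stage. If $d=0$, then $V$ is a character of finite order and there is nothing to prove. Assume $d\geq1$.

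\smallskip\noindent\emph{Step 1: reduction to an almost simple group.}
By Lemma~\ref{lem:weight} we may assume that the monodromy group is connected and semisimple. By Lemma~\ref{lem:isog} we may assume that the action lifts to its simply connected cover. Then $V$ is a direct sum of tensor products of irreducible representations $V'$ of the simple factors of this cover. Each $\End(V')$ is a summand of $\End(V)$, and it suffices to treat each non-trivial $V'$.

We may thus assume that $V$ is irreducible of rank $n\geq2$, with connected almost simple monodromy group $G\subseteq\SL_n$. After a further extension we may also assume the following:
\begin{itemize}
\item $\Gamma_K$ acts trivially on $\Lambda/\ell^2\Lambda$, for a stable lattice $\Lambda$ over the integers of a finite extension of $\mathbb Q_\ell$. Its image is then a torsion-free pro-$\ell$ group.
\item Each constituent of $\End(V)$ occurs, up to a Tate twist, in the cohomology of a smooth projective $K$-variety (Lemma~\ref{lem:formal}(i)).
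\end{itemize}

\noindent\emph{Step 2: fibring in curves.}
Choose a subfield $k\subseteq K$ of transcendence degree $d-1$. After finite extensions of $k$ and $K$, we have $K=k(C)$ with $C$ a smooth projective geometrically connected curve over $k$. Let $U\subseteq C$ be a dense open subset over which $V$ is lisse and the varieties of Step~1 extend to smooth projective families. Shrinking $U$ and enlarging $k$, we may assume that $S=C\setminus U$ consists of at least two points, all of them rational. Spread everything out over a model $B$ of $k$. This gives $\cC$, $\cU$ and $\cE$ as in Section~\ref{SS:setting}, and (H2) holds.

Each $\cA_j$ is pure by (H2) and has trivial determinant, so it has weight zero. Let $\alpha_1,\dots,\alpha_n$ be the Frobenius eigenvalues of $\cE$ at a closed point of $\cU$. The ratios $\alpha_a/\alpha_{a'}$ are Weil numbers of weight zero. So is $\alpha_a^n=\prod_{a'}\alpha_a/\alpha_{a'}$, and hence so is $\alpha_a$.

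For a closed point $y\in U$, the representation $\cE_y$ of $\Gamma_{k(y)}$ is therefore of Weil type, and $\End(\cE_y)$ is motivic by (H2). The induction hypothesis, in the form (ii), gives:
\begin{equation}\label{eq:stalks}
\cE_y\text{ is motivic for every closed point }y\in U.
\end{equation}

\noindent\emph{Step 3: the monodromy of the fibres.}
The Zariski closure of the image of $\pi_1(U_{\overline k})$ is normal in $G$, so it is finite or equal to $G$. If it is finite, it is trivial, since the image of $\Gamma_K$ is torsion-free. Over $k(y)(C)$, the representation $V$ is then the restriction of $\cE_y$, and we conclude by \eqref{eq:stalks}.

Suppose that it equals $G$. Specialization identifies the pro-$\ell$ fundamental groups of the geometric fibres of $\cU\to B$ \cite[XIII, Corollaire 2.9]{SGA1}. So the geometric monodromy of $\cE$ on every closed fibre is Zariski dense in $G$. On such a fibre, Grothendieck's local monodromy theorem shows that the eigenvalues of inertia at $S$ are roots of unity. They are congruent to $1$ modulo $\ell^2$, hence equal to $1$. Thus (H1) holds.

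\smallskip\noindent\emph{Step 4: conclusion.}
By Theorem~\ref{thm:relative}, $(V\boxtimes V^\vee)\otimes W$ is motivic over $k(C\times C)$ for some $W\neq0$. Apply Lemma~\ref{lem:formal}(iii) at the generic point of $C\times\{y\}$, for a general closed point $y\in U$. It shows that $V\otimes W_1$ is motivic over $k(y)(C)$, where $W_1=\cE_y^\vee\otimes W$ is a non-zero representation of $\Gamma_{k(y)}$. Replace $k$ by $k(y)$.

By Lemma~\ref{lem:formal}(iii) again, $\cE_x\otimes W_1$ is motivic for a general closed point $x\in U$. Over $k(x)$, the representation $W_1$ embeds in $\cE_x^\vee\otimes(\cE_x\otimes W_1)$. It is therefore motivic, by \eqref{eq:stalks} and Lemma~\ref{lem:formal}(ii),\,(iv). Finally $V$ embeds in $(V\otimes W_1)\otimes W_1^\vee$, so $V$ is motivic. \qed

\subsection{Proof of Theorem~\ref{thm:lift}}
Let $D_0$ be the kernel of $\widetilde H\to H$. Extending $K$, we may assume that both groups are connected. Choose a complement to $D_0$ in the connected centre of $\widetilde H$. Together with the derived group, it generates a subgroup that maps to $H$ by an isogeny. By Lemma~\ref{lem:isog}, applied to the fundamental group of a model, we obtain a continuous lift $\rho'$ of $\rho$ after a finite extension.

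Choose a faithful representation $R=\bigoplus R_a$ of $\widetilde H$ such that $D_0$ acts on each $R_a$ by a character. Then $\End(R_a)$ factors through $H$, so $\End(R_a\circ\rho')$ is motivic. By Theorem~\ref{thm:end}(i), the constituents of $R\circ\rho'$ have the form $V_i\otimes\chi_i$, with $V_i$ motivic and $\chi_i$ constant.

Choose a closed point $x$ of a model at which the $V_i$, and the composite of $\rho$ with a faithful representation of $H$, have Weil numbers as Frobenius eigenvalues. Extend the field of constants $\F_q$ so that $x$ becomes rational. Let $s$ be the semisimple part of $\rho'(\Fr_x)$, and let $D$ be a maximal torus of $\widetilde H$ containing $s$. Choose a splitting $D=D_0\times D_1$ and write $s=s_0s_1$.

The torus $D_1$ maps isomorphically onto a maximal torus of $H$, and $s_1$ maps to the semisimple part of $\rho(\Fr_x)$. The weights of a faithful representation generate the character group. Hence every character of $D$ takes $s_1$ to a Weil $q$-number. Every character takes $s$ to an $\ell$-adic unit, because $\rho'$ has compact image, and so the same holds for $s_0$. There is thus a continuous homomorphism $\zeta\colon\Gamma_K\to D_0(\Ql)$ that factors through $\Gamma_{\F_q}$ and sends $\Fr_x$ to $s_0$.

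Put $\widetilde\rho=\rho'\zeta^{-1}$, which is again a lift of $\rho$. The representation $R\circ\widetilde\rho$ is an iterated extension of representations $V_i\otimes\chi_i'$ with $\chi_i'$ constant. Its eigenvalues at $x$ are those of $R(s_1)$, which are Weil $q$-numbers. So each $\chi_i'$ is of Weil type, hence motivic by Lemma~\ref{lem:honda}. Therefore $\widetilde\rho$ is motivic. \qed

\section{Applications}

\subsection{Serre's question}
\begin{proof}[Proof of Corollary~\ref{cor:serre}]
The identity component $\cG_K^0$ is unchanged by finite extensions of $K$. Indeed, a semisimple motivic representation over such an extension is a summand of the restriction of its induction to $K$.

We must show that every surjection from the derived group of $\cG_K^0$ onto an adjoint semisimple group $H$ lifts to the simply connected cover $H^{\mathrm{sc}}$. Such a surjection extends to $\cG_K^0$. After a finite extension of $K$, it is given by a motivic homomorphism $\rho\colon\Gamma_K\to H(\Ql)$ with Zariski dense image. By Lemma~\ref{lem:isog}, we may assume that $\rho$ lifts to $\widetilde\rho\colon\Gamma_K\to H^{\mathrm{sc}}(\Ql)$.

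Let $R$ be an irreducible representation of $H^{\mathrm{sc}}$. Then $R\circ\widetilde\rho$ is irreducible with trivial determinant, and $\End(R)$ factors through $H$. So $R\circ\widetilde\rho$ is motivic by Theorem~\ref{thm:end}(i). Thus $\widetilde\rho$ defines a homomorphism $\cG_K\to H^{\mathrm{sc}}$, which gives the required lift.
\end{proof}

\subsection{Spin lifts}
\begin{proof}[Proof of Corollary~\ref{cor:spin}]
After an extension of degree at most two, $\Gamma_K$ acts through $\mathrm{SO}(V)$. Apply Theorem~\ref{thm:lift} to $\mathrm{GSpin}(V)\to\mathrm{SO}(V)$, whose kernel is $\mathbb G_m$. The algebra in the statement is a matrix algebra over $\Ql$. Its group of units contains $\mathrm{GSpin}(V)$, which acts on it by conjugation through the natural action of $\mathrm{SO}(V)$. Take for $\mathbb S$ its simple module.
\end{proof}

\subsection{Reduction to the adjoint representation}
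\begin{proof}[Proof of Corollary~\ref{cor:lie}]
If $V$ is motivic, so is $\mathfrak g\subseteq\End(V)$. Conversely, assume that $\mathfrak g$ is motivic. After a finite extension, the monodromy group $G$ is connected, and it is semisimple by Lemma~\ref{lem:weight}. Let $V'$ be an irreducible summand of $V$. It has trivial determinant, and $\End(V')$ is a representation of the adjoint group of $G$. Since $\mathfrak g$ is a faithful representation of that group, $\End(V')$ is motivic. Theorem~\ref{thm:end}(i) shows that $V'$ is motivic, and Lemma~\ref{lem:formal}(iv) concludes.
\end{proof}

\end{document}
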